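\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\mor}{\longrightarrow}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}

\title[A Diagonal Which Decomposes Only in Cohomology]{A Unirational Threefold Whose Diagonal Decomposes Only in Cohomology}
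\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Voisin has characterized the rationally connected threefolds with an integral cohomological decomposition of the diagonal, and has shown that for cubic threefolds such a decomposition implies one in the Chow group. We prove that this implication fails for rationally connected threefolds in general. We give an explicit unirational conic bundle, with an equation over $\Q$, whose integral cohomology is torsion free and algebraic but which is not universally $\CH_0$-trivial. We also treat Sarkisov's conic bundles with $H^3=0$, whose discriminant is a plane curve of degree $d$ and geometric genus one. For every $d\ge 7$ the very general one is not universally $\CH_0$-trivial, and hence not stably rational.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Statement of Results}

In \cite{Voi17}, Voisin determines which rationally connected threefolds pass one of the basic tests for stable rationality. Recall that a smooth projective complex variety $X$ has a \emph{Chow decomposition of the diagonal} if
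\begin{equation}\label{eq:dec}
\Delta_X=X\times\{o\}+Z\quad\text{in }\CH_{\dim X}(X\times X),
\end{equation}
where $o$ is a point and the integral cycle $Z$ is supported on $D\times X$ for a proper closed subset $D\subset X$. This is equivalent to the universal triviality of $\CH_0(X)$. If (\ref{eq:dec}) is only required in $H^*(X\times X,\Z)$, one speaks of a \emph{cohomological decomposition}. Thus
\[
\text{stably rational}\ \Longrightarrow\ \text{Chow decomposition}\ \Longrightarrow\ \text{cohomological decomposition}.
\]
Her result reads as follows.

\begin{theorem*}[Voisin]
A rationally connected threefold $X$ with intermediate Jacobian $(J,\theta)$ of dimension $n$ has a cohomological decomposition of the diagonal if and only if
\begin{itemize}
\item $H^3(X,\Z)$ is torsion free,
\item there is a universal codimension $2$ cycle on $J\times X$,
\item the minimal class $\theta^{n-1}/(n-1)!$ is algebraic.
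\end{itemize}
\end{theorem*}

The first condition is the obstruction of Artin and Mumford \cite{AM72}. The second fails for certain nodal quartic double solids \cite{Voi15}, and the third for the very general cubic threefold \cite{EGS25}. It is also proved in \cite{Voi17} that the two kinds of decomposition are equivalent for cubic threefolds. This leaves the question whether they are equivalent for all rationally connected threefolds. In other words, are the three conditions above the only obstructions to the universal triviality of $\CH_0$?

The sharpest test case is $H^3(X,\Z)=0$, where all three conditions are empty. Irrational threefolds of this kind go back to Sarkisov \cite{Sar82}. One takes a conic bundle whose discriminant is a nodal plane curve of degree $d$ and geometric genus one, and his rigidity theorem applies when $d\ge 12$. Rigidity says nothing about stable rationality. The theorem of Hassett, Kresch and Tschinkel \cite{HKT16}, which handles very general smooth discriminants of degree at least $6$, does not apply either. It asks for a degeneration to a reducible curve with smooth components, each carrying a nontrivial \'etale double cover, and there is no such curve of arithmetic genus one.

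Our aim is to answer the question in the negative and to show that Sarkisov's threefolds are, in general, not stably rational. We know of no earlier rationally connected threefold for which the two kinds of decomposition differ.

The idea is the following. A conic bundle over a rational surface is given by a Brauer class $\beta$, and it has torsion in $H^3$ when the ramification of $\beta$ consists of two separate pieces. A limit of connected curves is connected. However, if the limit has a multiple component, then the residues of the sheets that come together are \emph{added}. In this way one loop of ramification can be pinched into two. The general member then has the cohomology of a cellular variety, while the limit carries the obstruction of Artin and Mumford.

We need two facts to exploit this. The first is a computation along classical lines.

\begin{theorem*}[see \ref{thm:cohomology}]
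Let $X$ be a standard conic bundle over a rational surface whose discriminant is a smooth curve of genus one or a cycle of rational curves. Then $H^*(X,\Z)$ is torsion free and algebraic, and $X$ has a cohomological decomposition of the diagonal.
\end{theorem*}

The second is an instance of the specialization method of Voisin \cite{Voi15} and Colliot-Th\'el\`ene--Pirutka \cite{CP16}, in the form due to Schreieder \cite{Sch19a,Sch19b}, which puts no restriction on the singularities of the limit. The disjointness condition in it comes from Colliot-Th\'el\`ene and Ojanguren \cite{CO89}. This fact is not new, but the case we need has a short proof, which we include.

\begin{theorem*}[see \ref{thm:obstruction}]
A conic bundle whose Brauer class specializes to a sum of two disjoint classes has no Chow decomposition of the diagonal.
\end{theorem*}

Our contribution is to show that the hypotheses of these two theorems can hold at the same time. We first do so by an explicit equation.

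\begin{theorem*}[see \ref{thm:explicit}]
The unirational threefold
\[
z^2-xw^2=y(y-1)\big((1+x^2)y-x-3x^3\big)
\]
has a smooth projective model $X$ over $\C$ with $H^3(X,\Z)=0$. The diagonal of $X$ has a cohomological decomposition, but no Chow decomposition.
\end{theorem*}

Dimension three is the smallest possible for a variety with $\CH_0=\Z$, see Remark \ref{rem:dimension}. Finally we turn to Sarkisov's threefolds.

\begin{theorem*}[see \ref{thm:sarkisov}]
Let $d\ge 7$. Consider a very general plane curve of degree $d$ and geometric genus one, with a nontrivial \'etale double cover of its normalization. The associated standard conic bundle has a cohomological decomposition of the diagonal but no Chow decomposition. In particular it is neither stably rational nor retract rational.
\end{theorem*}

For $d\le 5$ these threefolds are rational. We do not decide the case $d=6$.

\section{Conic Bundles with Discriminant of Genus One}

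\subsection{Definitions and Conventions}

\begin{convention}\label{conv:fields}
The letter $\kappa$ denotes an algebraically closed field of characteristic different from $2$, and $S$ a smooth projective rational surface over $\kappa$ with function field $F=\kappa(x,y)$. For a field $L$ we write $H^i(L)=H^i(L,\Z/2)$. Thus $H^1(L)=L^*/L^{*2}$ and $H^2(L)=\Br(L)[2]$. A valuation of $F$ is \emph{divisorial} if it is the order along a curve on an iterated blow-up of $S$.
\end{convention}

For such a valuation $v$, the residue of a symbol is
\begin{equation}\label{eq:residue}
\partial_v(f,g)=\overline{f^{v(g)}g^{-v(f)}}\in H^1(\kappa(v)).
\end{equation}
The \emph{ramification curve} of $\beta\in H^2(F)$ on $S$ is the union of the irreducible curves $C$ with $\partial_C\beta\neq 0$. By \cite[Theorem 1]{AM72} the sequence
\begin{equation}\label{eq:AM}
0\mor H^2(F)\stackrel{\partial}{\mor}\bigoplus_{C\subset S}H^1(\kappa(C))\stackrel{r}{\mor}\bigoplus_{p\in S}\Z/2
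\end{equation}
is exact. Here the $p$-component of $r$ is the sum of the orders modulo $2$ over all branches through $p$, that is, over all points above $p$ on the normalizations of the curves $C$. We refer to the identity $r\partial=0$ as \emph{reciprocity}.

A \emph{standard conic bundle} is a flat morphism $X\mor S$ from a smooth projective threefold, of relative Picard rank one, whose fibres are plane conics. Its discriminant $D$ is the ramification curve of the class $\beta\in H^2(F)$ of the generic fibre. The fibres are smooth outside $D$, pairs of lines over the smooth points of $D$, and double lines over the nodes. Over the generic point of a component $C$ of $D$, the two lines are defined over the quadratic extension $\partial_C\beta$. We use the following existence theorem, see \cite{AM72}, \cite[\S5]{Sar82} and \cite[\S3]{Pro18}.

\begin{proposition}\label{prop:standard}
Let $\kappa=\C$ and $0\ne\beta\in H^2(F)$. Suppose that the ramification curve $D$ of $\beta$ on $S$ is nodal, and that the residues have odd order on both branches of each node. Then there is a standard conic bundle $X\mor S$ with class $\beta$ and discriminant $D$.
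\end{proposition}

We also use the usual properties of Chow decompositions for smooth projective varieties over an algebraically closed field of characteristic zero, see \cite[\S1]{CP16} and \cite{Mer08}. Their existence is a stable birational invariant. It follows from retract rationality. It is unaffected by an extension of algebraically closed fields, as one sees by spreading out.

\subsection{Essential Points}

Singular points of the ramification curve come in two kinds, and one kind can be removed by blowing up.

\begin{definition}
A closed point $p\in S$ is \emph{essential} for $\beta\in H^2(F)$ if some residue $\partial_C\beta$ has odd order on some branch of $C$ through $p$.
\end{definition}

\begin{lemma}\label{lem:inessential}
Suppose that $p$ is not essential for $\beta$, and let $e$ be the exceptional curve of the blow-up of $p$. Then $\partial_e\beta=0$ and no point of $e$ is essential. Consequently $\partial_v\beta=0$ for every divisorial valuation $v$ with centre $p$.
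\end{lemma}

\begin{proof}
Let $q\in e$. The branches through $q$ other than $e$ are proper transforms of branches through $p$, so their residues have even order. By reciprocity $\ord_q(\partial_e\beta)$ is even too. A function on $e\cong\PP^1$ with even order everywhere is a square, so $\partial_e\beta=0$, and $q$ is not essential. The last claim follows by induction on the number of blow-ups.
\end{proof}

\subsection{The Integral Cohomology}

By a \emph{cycle of rational curves} we mean a nodal curve with smooth rational components whose dual graph is a circle.

\begin{theorem}\label{thm:cohomology}
Let $\kappa=\C$. Suppose that the ramification curve $D$ of $\beta\in H^2(F)$ on $S$ is a smooth connected curve of genus one or a cycle of rational curves. Then there is a standard conic bundle $X\mor S$ with class $\beta$, and for every such $X$:
\begin{enumerate}[i)]
\item $H^*(X,\Z)$ is torsion free, vanishes in odd degrees and is generated by algebraic cycles;
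\item $X$ has a cohomological decomposition of the diagonal.
\end{enumerate}
\end{theorem}

\begin{proof}
If $D$ is a cycle, the residue on each component has odd order at two or more points. By reciprocity these points are nodes of $D$, so they are exactly the two nodes on that component. Hence Proposition \ref{prop:standard} applies in both cases. The threefold $X$ is rationally connected. So it is simply connected and $H^i(X,\OO_X)=0$ for $i>0$. In particular $b_2(X)=b_2(S)+1$ and $\Br(X)\cong H^3(X,\Z)_{\rm tors}$.

We first compute $b_3(X)$. Smooth conics and double lines have Euler characteristic $2$, and a pair of lines has Euler characteristic $3$. The smooth locus of $D$ is a curve of genus one or a union of copies of $\C^*$, so its Euler characteristic is $0$. Therefore
\[
2+2\big(b_2(S)+1\big)-b_3(X)=\chi(X)=2\chi(S)=2\big(b_2(S)+2\big),
\]
and $b_3(X)=0$.

Next let $\xi\in\Br(X)$. The Brauer group of a field surjects onto that of a smooth conic over it \cite[\S7.2]{CS21}, so $\xi$ is the pullback of some $\gamma\in\Br(F)$. Let $C\subset S$ be an irreducible curve. Its preimage in $X$ is a prime divisor of multiplicity one, and $\partial_C\gamma$ vanishes in the function field of this divisor. The algebraic closure of $\C(C)$ in that field is $\C(C)$ itself if $C\not\subset D$, and is the quadratic extension $\partial_C\beta$ otherwise. Hence
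\[
\partial_C\gamma\in\{0,\partial_C\beta\}\quad\text{for all }C.
\]
As $\Br(S)=0$, this gives $2\gamma=0$. Reciprocity at the nodes shows that if $\gamma$ ramifies on one component of $D$, then it ramifies on its neighbours. Since $D$ is connected, (\ref{eq:AM}) yields $\gamma\in\{0,\beta\}$, so $\xi=0$.

We conclude that $H^3(X,\Z)=0$. Since $X$ is simply connected, Poincar\'e duality and universal coefficients show that $H^*(X,\Z)$ is torsion free and concentrated in even degrees. All its classes are Hodge classes. Those of degree $2$ are algebraic by the Lefschetz theorem. Those of degree $4$ are algebraic because the integral Hodge conjecture holds for uniruled threefolds \cite{Voi06}. This proves i).

For ii), choose divisors $D_i$ and $1$-cycles $C_i$ whose classes form dual bases of $H^2(X,\Z)$ and $H^4(X,\Z)$. By the K\"unneth formula the cycle
\begin{equation}\label{eq:kunneth}
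\Pi=X\times\{o\}+\{o\}\times X+\sum_i\big(D_i\times C_i+C_i\times D_i\big)
\end{equation}
has the same class as $\Delta_X$. Only its first term dominates the first factor.
\end{proof}

\section{Specialization of the Brauer Class}

The purpose of this section is to prove the obstruction below.

\begin{definition}
Two classes $\beta_1,\beta_2\in H^2(F)$ are \emph{disjoint} if both are nonzero and, for every divisorial valuation $v$ of $F$, at least one of $\partial_v\beta_1$, $\partial_v\beta_2$ vanishes.
\end{definition}

\begin{theorem}[cf.\ \cite{Sch19a,Sch19b}]\label{thm:obstruction}
Let $R$ be a complete discrete valuation ring with residue field $\kappa$ and fraction field $K$ of characteristic zero. Let $f,g\in R[x,y]$ have nonzero reductions $\bar f,\bar g$, and suppose that
\[
(\bar f,\bar g)=\beta_1+\beta_2\quad\text{in }H^2(F)
\]
with $\beta_1,\beta_2$ disjoint. Let $X$ be a smooth projective variety over $\overline{K}$ whose function field is that of the conic $z_0^2=fz_1^2+gz_2^2$ over $\overline{K}(x,y)$. Then $X$ has no Chow decomposition of the diagonal.
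\end{theorem}

\subsection{Disjoint Classes}

Disjointness can be checked on a single surface.

\begin{lemma}\label{lem:disjoint}
Let $\beta_1,\beta_2\in H^2(F)$ be nonzero. Suppose that their ramification curves on $S$ have no common component, and that no point of $S$ is essential for both. Then $\beta_1$ and $\beta_2$ are disjoint.
\end{lemma}

\begin{proof}
The centre on $S$ of a divisorial valuation is a curve or a point. In the first case use the first hypothesis. In the second case use the second hypothesis and Lemma \ref{lem:inessential}.
\end{proof}

\begin{lemma}\label{lem:class}
Let $\beta_1,\beta_2$ be disjoint. Let $W$ be a smooth projective threefold over $\kappa$ with a morphism $W\mor S$ whose generic fibre is a smooth conic of class $\beta_1+\beta_2$. Then the image $\xi$ of $\beta_1$ in $H^2(\kappa(W))$ is nonzero and belongs to $\Br(W)$. Moreover $\xi$ restricts to zero at every point of the scheme $W$ which does not lie over the generic point of $S$.
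\end{lemma}

\begin{proof}
Put $L=\kappa(W)$. The kernel of $\Br(F)\mor\Br(L)$ is generated by $\beta_1+\beta_2$. As neither $\beta_1$ nor $\beta_2$ is zero, $\xi\neq 0$. Note that $\xi$ is also the image of $\beta_2$.

Let $\nu$ be the valuation of a prime divisor of $W$. If the divisor dominates $S$, then $\nu$ is trivial on $F$ and $\partial_\nu\xi=0$. Otherwise $\nu$ restricts to a multiple of a discrete valuation $v$ of $F$. We have $\operatorname{trdeg}_{\kappa(v)}\kappa(\nu)\le\operatorname{trdeg}_FL=1$, so $\kappa(v)$ has transcendence degree one over $\kappa$, and $v$ is divisorial by Zariski's lemma. By Tsen's theorem $\Br(\kappa(v))=0$, so the residue map is injective on $H^2(F_v)$, where $F_v$ is the completion. Hence one of $\beta_1,\beta_2$ vanishes over $F_v$. It follows that $\xi$ vanishes over the completion $L_\nu$.

In particular all residues of $\xi$ on $W$ vanish, and $\xi\in\Br(W)$ by purity. The Brauer group of the valuation ring of $L_\nu$ injects into $\Br(L_\nu)$, so $\xi$ also restricts to zero at the generic point of every divisor which does not dominate $S$. Points of $W$ of higher codimension have residue fields with trivial Brauer group, again by Tsen's theorem.
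\end{proof}

\subsection{Proof of Theorem \ref{thm:obstruction}}

Let $\YY\subset(\PP^1\times\PP^1\times\PP^2)_R$ be the closure of the hypersurface $z_0^2=fz_1^2+gz_2^2$ in $(\A^2\times\PP^2)_R$. It is proper and flat over $R$. Over the open subset of $\A^2_R$ where $fg$ is invertible it is a smooth conic bundle. Hence exactly one component of the special fibre $\YY_\kappa$ dominates $S=\PP^1_\kappa\times\PP^1_\kappa$, and the local ring $\OO$ of $\YY$ at its generic point is a discrete valuation ring. The fraction field of $\OO$ is $M=K(\YY_K)$. Its residue field $L$ is the function field of the conic $(\bar f,\bar g)$ over $F$.

Suppose that $X$ has a Chow decomposition. Then so does a resolution of $\YY_{\overline K}$. We may assume that the resolution, the point $o$ and the decomposition are defined over $K$, since a finite extension of $K$ does not change $\kappa$ or $\YY_\kappa$. Restrict (\ref{eq:dec}) to the generic point of the first factor and push forward. This gives
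\[
\delta=o_M\quad\text{in }\CH_0(\YY_M),
\]
where $\delta$ is the tautological $M$-point and $o\in\YY(K)=\YY(R)$. The specialization map \cite[\S20.3]{Ful98} for $\YY\times_R\operatorname{Spec}\OO$ turns this into
\[
\bar\delta=\bar o_L\quad\text{in }\CH_0\big((\YY_\kappa)_L\big),
\]
with $\bar\delta$ the tautological $L$-point and $\bar o\in\YY(\kappa)$.

Choose a dense open subset $V\subset\A^2_\kappa$ on which $\bar f\bar g$ is invertible and which misses the image of $\bar o$. Let $U$ be its preimage in $\YY_\kappa$. Then $U\mor V$ is smooth and proper, and $\bar\delta=0$ in $\CH_0(U_L)$. By resolution of singularities of threefolds, due to Cossart and Piltant \cite{CoPi} in positive characteristic, $U$ has a smooth projective compactification $W$ with a morphism to $S$. As $U\mor V$ is proper, $W\setminus U$ maps into $S\setminus V$. By the localization sequence,
\begin{equation}\label{eq:boundary}
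\bar\delta=\zeta\quad\text{in }\CH_0(W_L)
\end{equation}
for a $0$-cycle $\zeta$ supported on $(W\setminus U)_L$.

Let $\xi\in\Br(W)$ be the class of Lemma \ref{lem:class}. Restriction of $\xi$ to closed points, followed by corestriction, defines a homomorphism $\CH_0(W_L)\mor H^2(L)$, see \cite{Mer08}. It sends $\bar\delta$ to $\xi\neq 0$. It sends $\zeta$ to zero, because $\xi$ vanishes at every point of $W\setminus U$. This contradicts (\ref{eq:boundary}). \qed

\section{An Explicit Threefold}

For $t\in\C\setminus\{0,1\}$ we put
\[
g_t=y(y-1)\big((1+x^2)y-x(1+tx^2)\big).
\]

\begin{theorem}\label{thm:explicit}
The threefold $z^2-xw^2=g_t(x,y)$ is unirational. It is birational to a standard conic bundle $X_t$ with the following properties.
\begin{enumerate}[i)]
\item $H^*(X_t,\Z)$ is torsion free and algebraic, and $X_t$ has a cohomological decomposition of the diagonal.
\item Suppose that $t$ is transcendental, or that $t$ is a rational number whose numerator is divisible by an odd prime. Then $X_t$ has no Chow decomposition of the diagonal.
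\end{enumerate}
\end{theorem}

The proof consists of two computations of residues, one for $t\neq0$ and one for $t=0$. On $\PP^1\times\PP^1$ we write $F_a=\{x=a\}$ and $\Gamma_a=\{y=a\}$.

\begin{lemma}\label{lem:oneloop}
Let $\kappa=\C$ and $t\neq0,1$. On a suitable blow-up of $\PP^1\times\PP^1$, the ramification curve of $(x,g_t)$ is a cycle of eight rational curves.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph of $y=x(1+tx^2)/(1+x^2)$. The numerator and denominator are coprime because $t\neq1$. The graph passes through $(0,0)$ and, as $t\neq0$, through $(\infty,\infty)$. Blow up these two points and call the exceptional curves $E_0$ and $E_\infty$. On both of them $u=y/x$ is a coordinate.

Only the eight curves in the table below occur in the divisors of $x$ and $g_t$. Along $\Gamma_0,\Gamma_1,\Gamma_\infty$ and $\Gamma$, the function $x$ is a unit and $g_t$ has odd order. Along $F_0,F_\infty,E_0,E_\infty$, the function $x$ has order $\pm1$, and the leading terms of $g_t$ are respectively
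\[
y^2(y-1),\qquad -tx^3y(y-1),\qquad -x^2u(u-1),\qquad x^5u^2(u-t).
\]
So (\ref{eq:residue}) gives
\[
\begin{array}{c|c|c}
\text{curve}&\text{residue}&\text{has odd order where the curve meets}\\ \hline
\Gamma_1&x&F_\infty\text{ and }F_0\\
F_0&y-1&\Gamma_1\text{ and }\Gamma_\infty\\
\Gamma_\infty&x&F_0\text{ and }E_\infty\\
E_\infty&u-t&\Gamma_\infty\text{ and }\Gamma\\
\Gamma&x&E_\infty\text{ and }E_0\\
E_0&u(u-1)&\Gamma\text{ and }\Gamma_0\\
\Gamma_0&x&E_0\text{ and }F_\infty\\
F_\infty&y(y-1)&\Gamma_0\text{ and }\Gamma_1
\end{array}
\]
There are thus eight essential points, and they join the eight curves cyclically. Exactly two of the curves pass through each of them. These are a section of the projection to the $x$-line and a reduced component of a fibre, so they meet transversally.

All other singular points of the ramification curve are inessential. Resolve them by blowing up. By Lemma \ref{lem:inessential} no new exceptional curve is ramified, so the new ramification curve is the proper transform of the old one. This is the required cycle.
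\end{proof}

When $t$ becomes $0$, the curve $\Gamma$ breaks off a second copy of $F_\infty$. The next lemma shows that this pinches the cycle into two.

\begin{lemma}\label{lem:twoloops}
Over any field $\kappa$ as in Convention \ref{conv:fields}, the classes
\[
\beta_1=(x,\,y-1),\qquad \beta_2=\big(x,\ y((1+x^2)y-x)\big)
\]
are disjoint, and their sum is $(x,g_0)$.
\end{lemma}

\begin{proof}
The formula for the sum is bilinearity. The class $\beta_1$ ramifies exactly along $F_0,F_\infty,\Gamma_1,\Gamma_\infty$. Its essential points are the four points with $x\in\{0,\infty\}$ and $y\in\{1,\infty\}$.

The second entry of $\beta_2$ has even order along $\Gamma_\infty$. Its leading terms along $F_0$ and $F_\infty$ are the squares $y^2$ and $x^2y^2$. So $\beta_2$ ramifies exactly along $\Gamma_0$ and the graph of $y=x/(1+x^2)$, with residue $x$ on both. These two curves meet $F_0\cup F_\infty$ only where $y=0$. They therefore miss the essential points of $\beta_1$, and Lemma \ref{lem:disjoint} applies.
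\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
The substitution $x=s^2$ gives the rational threefold $(z-sw)(z+sw)=g_t(s^2,y)$, which proves unirationality. The generic fibre over the $(x,y)$-plane is the conic of class $(x,g_t)$. The existence of $X_t$ and part i) follow from Lemma \ref{lem:oneloop} and Theorem \ref{thm:cohomology}.

For ii), let $R=\overline{\Q}[[t]]$ if $t$ is transcendental. If the odd prime $p$ divides the numerator of $t\in\Q$, let $R$ be the ring of Witt vectors of $\overline{\mathbb{F}}_p$. In both cases $g_t\in R[x,y]$ reduces to $g_0$. Choose a smooth projective model of the threefold over $\overline{\Q(t)}$. By Lemma \ref{lem:twoloops} and Theorem \ref{thm:obstruction} it has no Chow decomposition over $\overline{K}$. Hence it has none over $\overline{\Q(t)}$ and none over $\C$. The same then holds for the birational variety $X_t$.
\end{proof}

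In particular, the integral cohomology of a unirational threefold does not determine whether its integral Chow motive is a sum of Lefschetz motives:

\begin{corollary}
Let $X=X_t$ be as in Theorem \ref{thm:explicit} ii), and let $\Pi$ be the cycle (\ref{eq:kunneth}). Then $\Delta_X-\Pi\in\CH^3(X\times X)$ is an idempotent correspondence which is homologically trivial but not algebraically trivial.
\end{corollary}

\begin{proof}
Since $\deg(C_i\cdot D_j)=\delta_{ij}$, the terms of $\Pi$ are orthogonal idempotents. So $\Delta_X-\Pi$ is idempotent, and it is homologically trivial by construction. If it were algebraically trivial, then (\ref{eq:dec}) would hold modulo algebraic equivalence. By \cite[Proposition 2.1]{Voi17} this implies a Chow decomposition.
\end{proof}

\begin{remark}\label{rem:dimension}
The products $X_3\times\PP^m$ give examples in every dimension at least three. There are none in smaller dimension with $\CH_0=\Z$. Indeed, a cohomological decomposition forces the N\'eron--Severi group to be torsion free, and a complex surface with $\CH_0=\Z$ and torsion free N\'eron--Severi group is universally $\CH_0$-trivial \cite{ACP17,Voi17}.
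\end{remark}

\section{Sarkisov's Threefolds}

Fix $d\ge3$. A \emph{triple of degree $d$}, over an algebraically closed field of characteristic zero, consists of
\begin{itemize}
\item a smooth projective curve $E$ of genus one,
\item the class $\eta$ of a nontrivial \'etale double cover of $E$,
\item a morphism $\varphi:E\mor\PP^2$ which is birational onto a curve of degree $d$.
\end{itemize}
By (\ref{eq:AM}) there is a unique class $\beta$ with residue $\eta$ along $\varphi(E)$ and no other residues on $\PP^2$. It is a symbol, because period equals index over the function field of a surface \cite{dJ04}. As $\eta$ is \'etale, $\beta$ has no essential points. By Lemma \ref{lem:inessential}, its ramification curve on an embedded resolution of $\varphi(E)$ is the smooth curve $E$. Over $\C$, Theorem \ref{thm:cohomology} therefore gives a standard conic bundle $X(E,\eta,\varphi)$, well defined up to birational equivalence.

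To make the words ``very general'' precise, choose the origin $e\in E$ so that $\varphi^*\OO(1)\cong\OO_E(de)$. Write $E$ in Legendre form $b^2=a(a-1)(a-\lambda)$ in such a way that $\eta$ is the class of the function $a$. Then $\varphi$ is given by three elements of $H^0(E,\OO_E(de))$, that is, by $3d$ coefficients $c_j$ in the basis of monomials $a^i,a^ib$. We call the triple \emph{generic} if these choices can be made with $\lambda,c_1,\ldots,c_{3d}$ algebraically independent over $\Q$. Over $\C$ this excludes countably many hypersurfaces in the parameter space $\A^{3d+1}$.

\begin{theorem}\label{thm:sarkisov}
Let $(E,\eta,\varphi)$ be a generic triple of degree $d\ge7$ over $\C$, and put $X=X(E,\eta,\varphi)$. Then $H^3(X,\Z)=0$ and $X$ has a cohomological decomposition of the diagonal. It has no Chow decomposition, and is therefore neither stably rational nor retract rational.
\end{theorem}

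\subsection{Degenerating to a Closed Path}

A \emph{closed path of length $d$} is a sequence of points $p_i\in\PP^2(\C)$, indexed by $i\in\Z/d$, with $p_i\neq p_{i+1}$. We write $\ell_i$ for the line through $p_i$ and $p_{i+1}$. It is important that both points and lines may be repeated. For a line $\ell$ we identify $H^1(\C(\ell))$ with the group of divisors of even degree on $\ell$ with coefficients in $\Z/2$.

\begin{lemma}\label{lem:family}
Let $(p_i)$ be a closed path of length $d\ge3$, and put $R=\C[[s]]$, $K=\C((s))$. There are a flat projective curve $\EE$ over $R$, a class $\eta\in H^1(K(\EE_K))$ and a finite $R$-morphism $\varphi:\EE\mor\PP^2_R$ such that:
\begin{enumerate}[i)]
\item over $\overline K$ these data form a generic triple of degree $d$;
\item the special fibre $\EE_0$ is a reduced cycle of rational curves $C_i$, $i\in\Z/d$, and $\varphi$ maps $C_i$ isomorphically onto $\ell_i$;
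\item $\eta$ is unramified along $C_i$, and its restriction to $C_i\cong\ell_i$ is $p_i+p_{i+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\EE'$ be the regular model of the Tate curve $\mathbb{G}_m/s^{d\Z}$ whose special fibre is a $d$-gon \cite[VII]{DR73}. Translation by $-1\in\mathbb{G}_m$ is an involution of $\EE'$. It acts freely on the generic fibre. On each side of the $d$-gon it acts by $u\mapsto-u$, where $u$ is a coordinate with its zero and pole at the two nodes. Let $\EE$ be the quotient and $\eta$ the class of the cover $\EE'\mor\EE$. In characteristic zero, taking the quotient commutes with base change. So $\EE_0$ is again a reduced $d$-gon. The cover is \'etale over the generic point of each side $C_i$, and it restricts to the double cover of $C_i$ branched at the two nodes.

Choose isomorphisms $C_i\cong\ell_i$ that send the node $C_{i-1}\cap C_i$ to $p_i$ and the node $C_i\cap C_{i+1}$ to $p_{i+1}$. They glue to a morphism $\varphi_0:\EE_0\mor\PP^2$. The preimage of a general line consists of one smooth point on each $C_i$. Lift these points to sections of $\EE$ by Hensel's lemma. Their sum defines an ample line bundle $\LL$ on $\EE$ which restricts to $\LL_0=\varphi_0^*\OO(1)$. The dualizing sheaf of $\EE_0$ is trivial, so $H^1(\EE_0,\LL_0)=0$. Hence $H^0(\EE,\LL)$ is a free $R$-module of rank $d$ which surjects onto $H^0(\EE_0,\LL_0)$. Any lift of the three sections defining $\varphi_0$ has no base points, by properness. It defines a finite morphism $\varphi$ for which ii) and iii) hold.

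It remains to choose the lift so that i) holds. The $j$-invariant of $E=\EE_{\overline K}$ has a pole at $s=0$, so its Legendre parameter $\lambda$ is transcendental. Fix an $R$-basis of $H^0(\EE,\LL)$ and an isomorphism $\LL_{\overline K}\cong\OO_E(de)$. Let $k\subset\overline K$ be the countable field generated by $\lambda$ and the entries of the matrix relating this basis to the monomial one. Each of the $3d$ coordinates of the lift may be chosen freely in a coset of $sR$, which is an uncountable set. So we can choose them algebraically independent over $k$. Then $\lambda,c_1,\ldots,c_{3d}$ are algebraically independent over $\Q$. In particular $\varphi_{\overline K}$ is a general projection of the elliptic normal curve of degree $d$, and is birational onto its image.
\end{proof}

\subsection{The Limit of the Brauer Class}

\begin{lemma}\label{lem:limit}
Let $\beta\in H^2(\overline K(x,y))$ be the class of the triple in Lemma \ref{lem:family}. After replacing $K$ by a finite extension and $R$ by its integral closure, we have $\beta=(f,g)$ for some $f,g\in R[x,y]$ with nonzero reductions. For every irreducible curve $C\subset\PP^2_\C$,
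\begin{equation}\label{eq:limit}
\partial_C(\bar f,\bar g)=\sum_{i\,:\,\ell_i=C}(p_i+p_{i+1}).
\end{equation}
\end{lemma}

\begin{proof}
Write $\beta=(f,g)$ with $f,g\in\overline K[x,y]$, and enlarge $K$ so that it contains the coefficients. Constants are squares in $\overline K$. So we may scale $f$ and $g$ to lie in $R[x,y]$ and have nonzero reductions. Only finitely many curves can carry a residue of $(f,g)$. After enlarging $K$ once more, we may thus assume that on $\PP^2_K$ the class $(f,g)$ has residue $\eta$ along $\varphi(\EE_K)$ and no other residues.

Let $\pi$ be a uniformizer of the new ring $R$. After this base change $\EE$ still has smooth generic fibre and reduced special fibre. Hence it is normal, and $\pi$ is a uniformizer along each $C_i$. As $\varphi$ is finite and birational onto its image, $\EE$ is the normalization of the divisor $\varphi(\EE)\subset\PP^2_R$.

We now use Kato's complex \cite[\S1]{Kat86} for the excellent scheme $B=\PP^2_R$:
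\[
H^3(K(x,y))\mor\bigoplus_{b\in B^{(1)}}H^2(\kappa(b))\mor\bigoplus_{b\in B^{(2)}}H^1(\kappa(b)).
\]
Here $B^{(i)}$ is the set of points of codimension $i$. The second map is the sum of the residues on the normalization of each divisor, followed by corestrictions. Consider the element $(\pi)\cup(f,g)$. It has residue $(\bar f,\bar g)$ along the special fibre and residue $(\pi)\cup\eta$ along $\varphi(\EE)$. Its other residues vanish.

The generic point of $C$ has codimension two in $B$. The points of $\EE$ above it are the generic points of those $C_i$ with $\ell_i=C$, and the residue field extensions are trivial. So the vanishing of the composite reads
\[
\partial_C(\bar f,\bar g)=\sum_{i\,:\,\ell_i=C}\partial_{C_i}\big((\pi)\cup\eta\big).
\]
By Lemma \ref{lem:family} iii), the $i$-th term is $\eta|_{C_i}=p_i+p_{i+1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sarkisov}}

The cohomological statements follow from Theorem \ref{thm:cohomology}. Every generic triple of degree $d$ arises by base change from a single one, defined over the algebraic closure of $\Q(\lambda,c_1,\ldots,c_{3d})$. By uniqueness, the same is true of its Brauer class. It is therefore enough to rule out a Chow decomposition for one generic triple over one algebraically closed field.

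To a triangle $T\subset\PP^2_\C$ whose sides have equations $m_1,m_2,m_3$, we attach the class $\beta_T=(m_1/m_3,\,m_2/m_3)$. It ramifies exactly along the three sides, and its residue on a side is the sum of the two vertices on that side. Its essential points are the three vertices.

Choose two triangles $A=A_1A_2A_3$ and $B=B_1B_2B_3$ with no common side and no common vertex, such that $B_1$ lies on the line $A_1A_3$. By Lemma \ref{lem:disjoint} the classes $\beta_A$ and $\beta_B$ are disjoint. Choose further distinct points $Q_1,\ldots,Q_{d-7}$ on the line $A_1A_2$, different from $A_1$ and $A_2$. Consider the closed path of length $d$
\[
B_1,\ A_1,\ Q_1,\ \ldots,\ Q_{d-7},\ A_2,\ A_3,\ B_1,\ B_2,\ B_3.
\]
Apply Lemmas \ref{lem:family} and \ref{lem:limit} to it. On the line $A_1A_3$ the right hand side of (\ref{eq:limit}) is
\[
(B_1+A_1)+(A_3+B_1)=A_1+A_3.
\]
On the line $A_1A_2$ it telescopes to $A_1+A_2$. Each of the other four sides is traversed once, and contributes the sum of its two vertices. So $(\bar f,\bar g)$ and $\beta_A+\beta_B$ have the same residues on $\PP^2_\C$, and they are equal by (\ref{eq:AM}). Theorem \ref{thm:obstruction} now shows that the conic bundle of this generic triple over $\overline K$ has no Chow decomposition of the diagonal. \qed

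\begin{remark}
For a generic triple of degree $d\le5$, quadratic transformations centred at points of $\varphi(E)$ reduce the curve to a cubic. By Lemma \ref{lem:inessential} they create no new ramification. Conic bundles over $\PP^2$ with cubic discriminant are rational \cite{Pro18}, so $X(E,\eta,\varphi)$ is rational. Thus $d=6$ is the only degree left open. The path used above needs at least seven steps.
\end{remark}

\begin{remark}
The limits in Sections 4 and 5 have a nonzero unramified Brauer class by Lemma \ref{lem:class}. In characteristic zero their smooth models therefore have no cohomological decomposition, although the general fibres do. So Theorem \ref{thm:obstruction} is false for cohomological decompositions. This is in contrast with the nodal degenerations of \cite{Voi15}, which obstruct both kinds.
\end{remark}

\end{document}
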